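\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}

\newcommand{\BF}{{\mathbb F}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\LR}{{\cal L}}
\newcommand{\NR}{{\cal N}}
\newcommand{\IR}{{\cal I}}
\newcommand{\HR}{{\cal H}}
\newcommand{\ER}{{\cal E}}
\newcommand{\ga}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Bet}{\operatorname{Beta}}
\newcommand{\Gam}{\operatorname{Gamma}}
\newcommand{\qed}{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1:\/} }{\qed}
\newenvironment{remark}{\medskip\noindent\underline{\it Remark:\/} }{\medbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

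\title{Canonical correlations and Minimax tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical tests of independence for two Gaussian populations, of dimensions $p$ and $q$, use only the sample canonical correlations. The group behind this reduction is not amenable, so the Hunt--Stein theorem does not say whether the reduction lowers the worst-case power. We answer this question when the alternative is a lower bound on the largest canonical correlation. If $\min(p,q)=1$, nothing is lost: the multiple correlation test is maximin and most stringent, in every dimension and for every sample size and level. The same holds for Hotelling's $T^2$-test, where the question goes back to Hunt and Stein. If $p,q\geq2$, something is always lost: no test based on the sample canonical correlations is maximin. The first result comes from a maximum principle for products of confluent hypergeometric functions. The second comes from continuing an integral over the Grassmannian of $2$-planes to imaginary values of one correlation.
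\end{abstract}

\tableofcontents

\vspace{1cm}

\subsubsection*{Two testing problems and their roots}

Let $\BF=\BR$, ${\mathbb C}$ or ${\mathbb H}$, and let $\beta=1/2$, $1$ or $2$ be half its real dimension. A Gaussian vector with parameters $(m,\Sigma)$ has density proportional to $\exp(-(w-m)^\dag\Sigma^{-1}(w-m))$, so $\Sigma$ is a fixed multiple of its covariance. Fix $p,q\geq1$ and $n\geq p+q$. We observe a $p\times n$ matrix $x$ and a $q\times n$ matrix $y$, in one of two models.

\begin{description}
\item[(I)] {\em Independence.} The columns of $\binom xy$ are independent centered Gaussian vectors, with unknown $\Sigma$. The {\em population roots} $\ga_1\geq\ga_2\geq\ldots$ are the squared canonical correlations, that is, the squared singular values of $\Sigma_{11}^{-1/2}\Sigma_{12}\Sigma_{22}^{-1/2}$.

\item[(II)] {\em The linear hypothesis.} Here $x=(I_p~~0)$. The columns of $y$ are independent Gaussian vectors with a common unknown $\Sigma$, and $y$ has mean $Mx$, with $M$ an unknown $q\times p$ matrix. The population roots are the squared singular values of $\Sigma^{-1/2}M$.
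\end{description}
Set
\begin{equation}
\Omega_\ga:=\{\mbox{parameters with population roots }(\ga,0,\ldots,0)\},
\end{equation}
where $\ga<1$ is always understood in (I). The usual null hypothesis is $\Omega_0$.

The rows of $x$ and of $y$ span two planes, which are points of $Gr(p,\BF^n)$ and $Gr(q,\BF^n)$. The {\em sample roots} $z_1\geq z_2\geq\ldots$ are the squared cosines of the angles between these planes. Their law depends only on the population roots.

A test is a measurable function $\varphi(x,y)\in[0,1]$, and its power is $E\varphi$. It has level $\alpha$ if its power is at most $\alpha$ on the null hypothesis. We call it {\em invariant} if it is a function of the sample roots. The tests of Wilks, Roy, Pillai and Lawley--Hotelling are all invariant. Adler and van Moerbeke \cite{AvM} wrote the Laplace transform of the null law of $\sum z_i$ as an integral over a Grassmannian, and found Painlev\'e-type equations for it and for the law of $z_1$.

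This paper asks whether one is right to keep only the sample roots. A level $\alpha$ test is {\em maximin} (or minimax) against a set of alternatives if it maximizes the infimum of the power over that set, among {\em all} level $\alpha$ tests. It is {\em most stringent} if it minimizes the largest gap between its power and the best power attainable at the same alternative. By the theorem of Hunt and Stein (1946; see \cite{LR,BM}), invariance under an amenable group costs nothing for either criterion. The group leading to the sample roots contains $GL_q(\BF)$, which is not amenable for $q\geq2$. Stein showed, in a different testing problem, that the conclusion can fail for this group (see \cite{LR}).

\subsubsection*{One root: the $R^2$-test and the $T^2$-test are minimax}

Let $p=1$, so that there is a single sample root $z$. In (I) it is the squared multiple correlation $R^2$. In (II), $(n-1)z/(1-z)$ is Hotelling's $T^2$. The following theorem is proved in section 3.

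\begin{theorem}\label{one}
In model {\rm(I)} or {\rm(II)}, let $p=1$, $n>q$, $0\leq\ga_0<\ga$ and $0<\zeta<1$. Then, for every test $\varphi$,
\begin{equation}
\sup_{\Omega_{\ga_0}}E\varphi\leq P_{\ga_0}(z>\zeta)
\quad\Longrightarrow\quad
\inf_{\Omega_\ga}E\varphi\leq P_\ga(z>\zeta).
\end{equation}
Consequently, at every level, the $R^2$-test and the $T^2$-test of the hypothesis $\ga_1\leq\ga_0$ are maximin against each alternative $\ga_1\geq\ga$, and they are most stringent.
\end{theorem}

The classical question is the case $\BF=\BR$, $\ga_0=0$. For the $T^2$-test, Giri, Kiefer and Stein \cite{GKS} settled $q=2$, $n=3$, and Linnik, Pliss and \v{S}alaevski\u{\i} \cite{LPS} settled $q=2$, $n=4$. \v{S}alaevski\u{\i} \cite{Sal} announced the general statement and published a proof for $q=2$; see the account in Anderson \cite[\S5.6]{And}. For the $R^2$-test, Giri and Kiefer \cite{GK2} settled $q=2$, $n=3$. A complex analogue was studied by Khalfina \cite{Kha}. In higher dimension, minimax properties were obtained in limiting regimes, such as $\ga\to0$ \cite{GK1}. We know of no earlier proof of the exact statement for real populations with $q\geq3$.

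\subsubsection*{Several roots: no invariant test is minimax}

Schwartz \cite{Sch} proved that the test based on $\sum z_i$ is locally minimax, that is, minimax to first order as the alternative approaches the null. One might therefore expect Theorem \ref{one} to extend to all $p$. Section 4 shows that it fails for every choice of the remaining parameters.

\begin{theorem}\label{two}
In model {\rm(I)} or {\rm(II)}, let $p,q\geq2$, $n\geq p+q$, $\ga>0$ and $0<\alpha<1$. Let $\pi^*$ be the largest power on $\Omega_\ga$ of an invariant level $\alpha$ test of $\Omega_0$. Then there is a level $\alpha$ test $\psi$ with
\begin{equation}
\inf_{\Omega_\ga}E\psi>\pi^*.
\end{equation}
For $\BF=\BR$, one can choose $\psi$ so that $\inf_{\ga_1\geq\ga}E\psi>\pi^*$.
\end{theorem}

Model (I) is symmetric in $p$ and $q$. For $q=1$, model (II) leads to the $F$-test, to which the Hunt--Stein theorem applies. Thus, for real populations and all $n$, $\alpha$, $\ga$,
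$$
\mbox{\em some invariant test is maximin against }\ga_1\geq\ga
\quad\Longleftrightarrow\quad\min(p,q)=1 .
$$

The last sentence of Theorem \ref{two}, and nothing else in the paper, uses the recent monotonicity theorem of \cite{Mono}. The proof gives no formula for $\psi$ and no estimate of the gain. Other invariant alternatives, such as $\sum\ga_i\geq\ga$, are not treated here.

\subsubsection*{Confluent hypergeometric functions and an integral equation}

For $t,\xi\in[0,\infty)^q$, write $|t|=\sum t_i$, and define
\begin{equation}\label{K}
K(t,\xi):=\prod_{i=1}^q e^{(t_1+\ldots+t_{i-1})\xi_i}\,{}_1F_1(a_i;\beta;t_i\xi_i),
\qquad a_i=\beta(n-i+1).
\end{equation}
The two models are handled together by means of a random variable $G$ and a constant $\kappa(\ga)$:
\begin{equation}\label{G}
\begin{array}{lll}
\mbox{(I):}& G\sim\Gam(\beta n),&\kappa(\ga)=(1-\ga)^{\beta n},\\
\mbox{(II):}& G=1,&\kappa(\ga)=e^{-\ga}.
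\end{array}
\end{equation}
Set $\hat K(t,\xi):=E\,K(Gt,\xi)$. Theorem \ref{one} rests on the next statement, which is proved in section 2.2.

\begin{theorem}\label{three}
Let $n>q$, $0<\zeta<1$ and $|\xi^0|<\ga$. There is a finite positive measure $\Lambda\neq0$ on the simplex $\{|\xi|=\ga\}$ such that
\begin{equation}\label{sweep}
\int\hat K(t,\xi)\,\Lambda(d\xi)-\hat K(t,\xi^0)\quad
\begin{cases}\leq0&\mbox{for }|t|\leq\zeta,\\ \geq0&\mbox{for }\zeta\leq|t|\leq1.\end{cases}
\end{equation}
\end{theorem}

For $\xi^0=0$, this says that $\int\hat K(t,\xi)\Lambda(d\xi)$ is constant on $|t|=\zeta$. The reduction of the minimax problem to this Fredholm equation, by means of the triangular group, is due to Giri, Kiefer and Stein \cite{GKS,GK2}. The difficulty is to find a {\em positive} solution, which they did in their cases by explicit computation. We do not compute the solution. We show that $K(t,\cdot)$ is an eigenfunction, with eigenvalue $|t|$, of an operator that obeys a maximum principle. The measure $\Lambda$ then plays the role of a harmonic measure.

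\section{Likelihood ratios on flags and Grassmannians}

\subsection{The triangular group}

Apply the Gram--Schmidt procedure to the rows of $y$, so that
$$
y=gU,\qquad UU^\dag=I_q,
$$
where $g$ lies in the group ${\cal T}$ of lower triangular matrices with positive diagonal. The frame $U$ records the flag spanned by the successive rows of $y$. Let $V$ be a $p\times n$ matrix whose rows are an orthonormal basis of the row space of $x$, chosen as a measurable function of that space. In (II) take $V=x$. The sample roots are the squared singular values of the $q\times p$ matrix
\begin{equation}
r:=UV^\dag .
\end{equation}
The pair $(U,V)$ is a maximal invariant for the action
\begin{equation}\label{group}
(x,y)\mapsto(A_1x,A_2y),\qquad A_2\in{\cal T},
\end{equation}
where $A_1\in GL_p(\BF)$ in (I) and $A_1=I$ in (II). This action preserves each $\Omega_\ga$.

Let $P_0$ be the law with $\Sigma=I$ and mean zero. Under $P_0$, the matrices $x,g,U$ are independent and $U$ is uniformly distributed. By Bartlett's decomposition, the entries of $g$ are independent, $g_{ii}^2\sim\Gam(a_i)$, and $g_{ij}$ has density proportional to $e^{-|w|^2}$ for $j<i$. The matrix $r$ is distributed as a corner of a Haar unitary matrix. Its density is proportional to $\prod(1-z_i)^{\beta(n-p-q+1)-1}$ on the ball $\|r\|<1$. Here $\|\cdot\|$ is the operator norm, which for vectors is the Euclidean norm.

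\subsection{Alternatives of rank one}

For $\theta\in\BF^q$ with $\|\theta\|^2=\ga$, define a law $P_\theta$ as follows. In (I), take
$$
\Sigma^{-1}=\begin{pmatrix}I_p&-e_1\theta^\dag\\-\theta e_1^\dag&I_q\end{pmatrix},
$$
which is a point of $\Omega_\ga$. In (II), take $\Sigma=I$ and $M=\theta v^\dag$, and average over $v$, uniform on the unit sphere of $\BF^p$. This is a mixture of points of $\Omega_\ga$. The computations below are classical; compare \cite{GK1,GKS,GK2}.

\begin{lemma}\label{LR}
{\rm(i)} At each point of $\Omega_\ga$, the matrix $rr^\dag$ has the same law as under some $P_\theta$ with $\|\theta\|^2=\ga$.

{\rm(ii)} The density of $(U,V)$ under $P_\theta$, relative to its law under $P_0$, is
\begin{equation}\label{ratio}
\kappa(\ga)\,E\exp\left(2\sqrt G\,\re(\theta^\dag g\,r\,v)\right).
\end{equation}
Here $G,g,v$ are independent, with the laws given above.

{\rm(iii)} Let $p=1$ and $t_i=|r_i|^2$, so that $z=|t|$. Let $\bar P_\xi$ be the average of $P_\theta$ over $\theta_i=\sqrt{\xi_i}\,\epsilon_i$, with independent uniform unit scalars $\epsilon_i\in\BF$. Then the density of $(U,V)$ under $\bar P_\xi$ is $\kappa(|\xi|)\hat K(t,\xi)$.
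\end{lemma}

\begin{proof}
(i) In (I), the action (\ref{group}) turns both diagonal blocks of $\Sigma^{-1}$ into identity matrices. The off-diagonal block has rank at most one, and a unitary $A_1$ brings it to the form $-\theta e_1^\dag$. In (II), the action gives $\Sigma=I$ and $M=\theta v^\dag$ for some unit vector $v$. The law of $rr^\dag$ does not depend on $v$, since $rr^\dag$ is unchanged by a unitary transformation of the first $p$ columns of $y$. In both models $\|\theta\|^2=\ga$, because the population roots are preserved.

(ii) The required density is the conditional expectation of $dP_\theta/dP_0$ given $(U,V)$. In (II), before averaging over $v$, the likelihood ratio is $\kappa(\ga)\exp(2\re\theta^\dag yx^\dag v)$, and $yx^\dag=gr$. In (I), it is $\kappa(\ga)\exp(2\re\theta^\dag yx^\dag e_1)$. By unitary invariance, given $V$, the vector $x^\dag e_1$ is distributed as $\sqrt G\,V^\dag v$.

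(iii) If $v$ is uniform on the unit sphere of $\BR^d$, then
\begin{equation}\label{sphere}
E\,e^{2w\cdot v}={}_0F_1(d/2;\|w\|^2).
\end{equation}
Fix $G$ and $v$ in (\ref{ratio}). Integrating over $g_{ij}$, $j<i$, gives the factor $e^{Gt_j\xi_i}$. Integrating over $\epsilon_i$ and then over $g_{ii}$ gives
$E\,{}_0F_1(\beta;Gt_i\xi_ig_{ii}^2)={}_1F_1(a_i;\beta;Gt_i\xi_i)$.
\end{proof}

\section{A maximum principle}

Throughout this section $\Delta_\ga:=\{\xi\in[0,\infty)^q:|\xi|\leq\ga\}$. The only property of the numbers $a_i$ that we use is
$$
a_i\geq\max(1,\beta),
$$
which holds because $n>q$. Positive measures will be produced by the following standard form of the Hahn--Banach theorem.

\begin{lemma}\label{HB}
Let $X$ be a compact metric space. Let $\HR\subset C(X)\times\BR$ be a convex cone containing $\pm(h_0,c_0)$, where $h_0\geq1$. Suppose that $c\geq0$ whenever $(h,c)\in\HR$ and $h\geq0$. Then there is a finite positive measure $\Lambda$ on $X$ with $\int h\,d\Lambda\leq c$ for all $(h,c)\in\HR$.
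\end{lemma}

\begin{proof}
The functional $N(f)=\inf\{c:(h,c)\in\HR,~h\geq f\}$ is sublinear, and $|N(f)|\leq c_0\sup|f|$. Choose a linear functional $\Lambda\leq N$. It is positive, because $N(f)\leq0$ when $f\leq0$.
\end{proof}

\subsection{An eigenvalue equation and a product formula}

\begin{proposition}\label{key}
Let $\xi\in[0,\infty)^q$.

{\rm(A)} There are a vector $w_\xi\in\Delta_1$ and a finite positive measure $J_\xi$ on $\Delta_{|\xi|}$ such that the operator
\begin{equation}\label{gen}
\LR h(\xi):=w_\xi\cdot\nabla h(\xi)+\int\bigl(h(\eta)-h(\xi)\bigr)J_\xi(d\eta)
\end{equation}
satisfies $\LR K(t,\cdot)(\xi)=|t|\,K(t,\xi)$ for all $t\in[0,\infty)^q$.

{\rm(B)} For each $u\geq0$, there is a probability measure $\Pi$ on $\Delta_{|\xi|+u}$ such that
\begin{equation}\label{product}
e^{u|t|}K(t,\xi)=\int K(t,\eta)\,\Pi(d\eta)\qquad\mbox{for all }t\in[0,\infty)^q.
\end{equation}
\end{proposition}

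\begin{proof}
We use induction on $q$ and write $K=K_q$. Both statements are trivial for $q=0$, where $K_0=1$.

\medbreak\noindent{\em Step 1: {\rm(A)} and {\rm(B)} in dimension $q-1$ imply {\rm(A)} in dimension $q$.}
Write $t=(t',t_q)$, $\xi=(\xi',\xi_q)$, $a=a_q$ and $\Phi(s)={}_1F_1(a;\beta;s)=\sum c_ks^k$. Then
\begin{equation}\label{rec}
K_q(t,\xi)=K_{q-1}(t',\xi')\,e^{|t'|\xi_q}\,\Phi(t_q\xi_q).
\end{equation}
Let $X\sim\Bet(a-1,1)$, with $X=0$ if $a=1$. Thus $EX^k=(a-1)/(a-1+k)$ for $k\geq1$. We have
\begin{equation}\label{saw}
s\Phi(s)=s\Phi'(s)+(a-\beta)\bigl(E\Phi(Xs)-\Phi(s)\bigr),
\end{equation}
because, for $k\geq1$, the coefficient of $s^k$ on the right is
$$
c_k\left(k-\frac{(a-\beta)k}{a-1+k}\right)=c_k\,\frac{k(\beta+k-1)}{a+k-1}=c_{k-1}.
$$

Suppose first that $\xi_q>0$. From (\ref{rec}) and (\ref{saw}),
\begin{equation}\label{step}
|t|K_q=\frac{\partial K_q}{\partial\xi_q}+\frac{a-\beta}{\xi_q}\bigl(Ef_X(t)-K_q\bigr),
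\end{equation}
where, for $0\leq s\leq1$,
$$
f_s(t):=\left[e^{(1-s)\xi_q|t'|}K_{q-1}(t',\xi')\right]e^{|t'|s\xi_q}\,\Phi(t_qs\xi_q).
$$
Apply (B) in dimension $q-1$ to the bracket, with $u=(1-s)\xi_q$. By (\ref{rec}), $f_s$ becomes an average of functions $K_q(\cdot,(\eta',s\xi_q))$ with
$$
|\eta'|+s\xi_q\leq|\xi'|+(1-s)\xi_q+s\xi_q=|\xi|.
$$
Consider the set of all functions $\int K_q(\cdot,\eta)\Pi(d\eta)$, where $\Pi$ is a probability measure on $\Delta_{|\xi|}$. It is convex, and by weak compactness it is closed under pointwise limits. It contains every $f_s$, and hence, by Riemann sums, it contains $Ef_X$. If $\Pi$ represents $Ef_X$, then (\ref{step}) is statement (A), with $w_\xi=e_q$ and $J_\xi=(a-\beta)\xi_q^{-1}\Pi$.

If $\xi_q=0$, then $K_q=K_{q-1}$ and $\partial K_q/\partial\xi_q=(|t'|+at_q/\beta)K_q$. Therefore
$$
|t|K_q=\frac\beta a\,\frac{\partial K_q}{\partial\xi_q}+\Bigl(1-\frac\beta a\Bigr)|t'|K_{q-1}.
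$$
Now (A) in dimension $q-1$ gives (A), with
$$
w_\xi=\bigl((1-\beta/a)w_{\xi'},~\beta/a\bigr),\qquad J_\xi=(1-\beta/a)\,J_{\xi'}\otimes\delta_0 .
$$

\medbreak\noindent{\em Step 2: {\rm(A)} implies {\rm(B)} in the same dimension.}
Put $\Gamma=|\xi|+u$, and consider a finite sum with real coefficients,
$$
h(s,\eta)=\sum_jb_j\,e^{s|t^j|}K(t^j,\eta),
$$
on the compact set $D=\{s\geq0,~\eta\in[0,\infty)^q,~s+|\eta|\leq\Gamma\}$. By (A), $\partial_sh=\LR h$.

Let $\ep>0$, and suppose that $h+\ep s$ attains its minimum over $D$ at a point $(s,\eta)$ with $s>0$. Since $|w_\eta|\leq1$, a short segment from this point in the direction $(-1,w_\eta)$ stays in $D$. Hence
$$
w_\eta\cdot\nabla h\geq\partial_sh+\ep .
$$
The integral in (\ref{gen}) is nonnegative at this point, because $\{s\}\times\Delta_{|\eta|}\subset D$. So $\LR h\geq\partial_sh+\ep$, a contradiction. The minimum is therefore attained at $s=0$. Letting $\ep\to0$, we obtain
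$$
h(0,\cdot)\geq0\mbox{ on }\Delta_\Gamma\quad\Longrightarrow\quad h(u,\xi)\geq0 .
$$
Apply Lemma \ref{HB} to the pairs $(h(0,\cdot),h(u,\xi))$. They form a linear space, and the choice $t=0$ gives the pair $(1,1)$. The resulting measure satisfies (\ref{product}) and has mass one.
\end{proof}

\begin{remark}
For $q=1$, $\LR$ generates a self-similar saw-tooth process, of the kind studied by Carmona, Petit and Yor \cite{CPY}. For general $q$ one may picture a cascade. The coordinate $\xi_q$ grows at unit speed and occasionally loses a random fraction of itself. The amount lost is spent as running time for the cascade of the other coordinates. The sum $|\xi|$ never jumps upwards, so it cannot pass the value $\ga$ without hitting it. This explains why $\Lambda$ lives on $|\xi|=\ga$. The proofs do not require this process, nor any regularity of $w_\xi$ and $J_\xi$ in $\xi$.
\end{remark}

\subsection{A positive solution of the integral equation}

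\begin{proof}[Proof of Theorem \ref{three}]
Let $|t|\leq1$ and $\xi\in\Delta_\ga$. Since ${}_1F_1(a;\beta;s)=O(s^{a-\beta}e^s)$ as $s\to\infty$, the function $K(Gt,\xi)$ and its $\xi$-gradient are bounded by a polynomial in $G$ times $e^{\ga G}$. In (I) we have $\ga<1$. So in both models we may replace $t$ by $Gt$ in Proposition \ref{key}(A) and take expectations:
\begin{equation}\label{hat}
\LR\hat K(t,\cdot)=|t|\,E\bigl[G\,K(Gt,\cdot)\bigr]=|t|\,\NR\hat K(t,\cdot).
\end{equation}
Here $\NR$ is the identity in (II), and $\NR=\beta n+\xi\cdot\nabla$ in (I). The latter formula follows from $K(Gt,\xi)=K(t,G\xi)$ and the integration by parts $E[Gf(G)]=E[\beta nf(G)+Gf'(G)]$. In both models $\NR\hat K(t,\cdot)>0$.

Consider the convex cone of finite sums
$$
h=\sum_jb_j\hat K(t^j,\cdot),\qquad|t^j|\leq1,\quad b_j(\zeta-|t^j|)\geq0 .
$$
By (\ref{hat}), each of them satisfies
\begin{equation}\label{super}
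\LR h\leq\zeta\,\NR h\qquad\mbox{on }\Delta_\ga .
\end{equation}
We claim that if $h\geq0$ on $\{|\xi|=\ga\}$, then $h\geq0$ on $\Delta_\ga$. Otherwise $h$ has a negative minimum at a point with $|\xi|<\ga$. At this point $\partial_ih\geq0$ and $\xi_i\partial_ih=0$ for all $i$, and the integral in (\ref{gen}) is nonnegative. Thus $\LR h\geq0$ and $\NR h<0$, which contradicts (\ref{super}).

Now apply Lemma \ref{HB} on $\{|\xi|=\ga\}$ to the pairs $(h,h(\xi^0))$, with $h_0=\hat K(t,\cdot)$ for some $t$ with $|t|=\zeta$. This gives a positive measure with $\int h\,d\Lambda\leq h(\xi^0)$. The choices $h=\pm\hat K(t,\cdot)$ yield (\ref{sweep}). Equality holds for $|t|=\zeta$, so $\Lambda\neq0$.
\end{proof}

\section{The minimax property of the $R^2$-test and the $T^2$-test}

We use the Hunt--Stein theorem in the following form (\cite[\S\S6.5, 8.5]{LR}, \cite{BM}). {\em Let a second countable, locally compact, amenable group act measurably on a Euclidean sample space, preserving a dominated family of laws. For each test $\varphi$ there is a test $\psi$, invariant under the group, whose power at any parameter lies between the infimum and the supremum of the power of $\varphi$ over the orbit of that parameter.}

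\begin{proof}[Proof of Theorem \ref{one}]
For $p=1$, the group (\ref{group}) is amenable: ${\cal T}$ is solvable, and $GL_1(\BF)$ is the product of $\BR_{>0}$ and a compact group. Replacing $\varphi$ by the test $\psi$ above does not increase $\sup_{\Omega_{\ga_0}}E\varphi$ and does not decrease $\inf_{\Omega_\ga}E\varphi$. So we may assume that $\varphi$ is a function of $(U,V)$.

Let $\varphi^*$ be the indicator of $z=|t|>\zeta$. Choose any $\xi^0$ with $|\xi^0|=\ga_0$, and take $\Lambda$ from Theorem \ref{three}. By (\ref{sweep}),
$$
(\varphi^*-\varphi)\left(\int\hat K(t,\xi)\Lambda(d\xi)-\hat K(t,\xi^0)\right)\geq0 .
$$
Integrate against $P_0$ and use Lemma \ref{LR}(iii):
$$
\frac1{\kappa(\ga)}\int\bar E_\xi(\varphi^*-\varphi)\,\Lambda(d\xi)
\geq\frac1{\kappa(\ga_0)}\bar E_{\xi^0}(\varphi^*-\varphi)\geq0 .
$$
The last inequality is the assumption on $\varphi$. As $\Lambda\neq0$, there is a point $\xi$ with $|\xi|=\ga$ and $\bar E_\xi\varphi\leq\bar E_\xi\varphi^*=P_\ga(z>\zeta)$. Since $\bar P_\xi$ is a mixture of points of $\Omega_\ga$, the implication in the theorem follows.

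Applied to a constant test, this implication shows that $P_\ga(z>\zeta)$ is nondecreasing in $\ga$. Hence $\varphi^*$ has level $P_{\ga_0}(z>\zeta)$ on $\ga_1\leq\ga_0$, and it is maximin against $\ga_1\geq\ga$.

Finally, the full linear group preserves the hypothesis and is transitive on $\Omega_\ga$. So the best power attainable at a point of $\Omega_\ga$ is a function $\pi(\ga)$ of $\ga$ alone. For any test $\varphi$ of the same level,
$$
\sup_{\ga>\ga_0}\Bigl(\pi(\ga)-\inf_{\Omega_\ga}E\varphi\Bigr)\geq\sup_{\ga>\ga_0}\bigl(\pi(\ga)-P_\ga(z>\zeta)\bigr).
$$
Thus $\varphi^*$ is most stringent.
\end{proof}

\begin{remark}
Unknown nuisance means are removed by adding translations to the group, which remains amenable. The only effect is to lower $n$. Thus Theorem \ref{one} also covers the $R^2$-test with unknown means and the two-sample $T^2$-test.
\end{remark}

\section{The loss of power when there are several roots}

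In this section $p,q\geq2$, and $\ga$ and $\alpha$ are fixed.

\subsection{The best invariant test and least favorable measures}

Let $\lambda$ be a probability measure on the sphere $\Theta=\{\theta\in\BF^q:\|\theta\|^2=\ga\}$. Take $\theta$ with law $\lambda$, independent of $G$ and $g$, and set
\begin{equation}
Z:=\sqrt G\,g^\dag\theta,\qquad G':=\|g^\dag\theta\|^2/\ga .
\end{equation}
Realize $g$ through $y=gU$, with $y$ a standard Gaussian matrix. Then $G'=\|\theta^\dag y\|^2/\ga$. So $G'\sim\Gam(\beta n)$, independently of $\theta$ and $G$. Define
\begin{equation}\label{LF}
L(r):=E\,{}_0F_1(\beta p;\|r^\dag Z\|^2),\qquad F(r):=\int L(Qr)\,dQ,
\end{equation}
where $dQ$ is Haar measure on the unitary group of $\BF^q$.

By Lemma \ref{LR}(ii) and (\ref{sphere}), $\kappa(\ga)L$ is the likelihood ratio of $(U,V)$ for the mixture $\int P_\theta\,d\lambda$. It depends only on $rr^\dag$. Its conditional expectation given the sample roots is $\kappa(\ga)F$, which is therefore the likelihood ratio of the sample roots. The function $F$ does not depend on $\lambda$, because $\|Z\|^2=\ga GG'$.

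Put $\sg_*=1/(2\sqrt\ga)$ in (I) and $\sg_*=\infty$ in (II). Then
\begin{equation}\label{moment}
E\,e^{4\sg\|Z\|}<\infty\qquad\mbox{for }\sg<\sg_*,
\end{equation}
where in (I) we use $2\sqrt{GG'}\leq G+G'$. So $L$ and $F$ are real analytic on the ball $\|r\|<2\sg_*$, which contains the unit ball. Moreover $F(0)=1$, $F$ increases with each singular value of $r$, and its radial derivative is positive for $r\neq0$.

By the Neyman--Pearson lemma, the best invariant test is the indicator $\varphi^*$ of $\{F>c\}$, for some $c>1$. Its power on $\Omega_\ga$ is $\pi^*$. Since $0<\alpha<1$, the hypersurface $\{F=c\}$ meets the open unit ball.

\begin{proposition}\label{never}
There is no probability measure $\lambda$ on $\Theta$ for which $L$ is constant on $\{F=c,~\|r\|<1\}$.
\end{proposition}

The proof occupies sections 4.2--4.4. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{two}]
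Consider the tests $\psi$ that are functions of $rr^\dag$ and satisfy $E_0\psi\leq\alpha$. They have level $\alpha$, by Lemma \ref{LR}(i). Their power functions $\theta\mapsto E_\theta\psi$ form a convex subset of $C(\Theta)$.

Suppose this subset misses the open convex set $\{f:\min f>\pi^*\}$. By separation, there is a probability measure $\lambda$ with $\int E_\theta\psi\,d\lambda\leq\pi^*$ for all these tests. So $\varphi^*$ is most powerful against the likelihood ratio $\kappa(\ga)L$. By the necessity part of the Neyman--Pearson lemma and by continuity, there is a constant $c'$ such that, in the unit ball, $L\geq c'$ on $\{F>c\}$ and $L\leq c'$ on $\{F<c\}$. Then $L=c'$ on $\{F=c,~\|r\|<1\}$, contrary to Proposition \ref{never}.

Hence some $\psi$ has $\min_\Theta E_\theta\psi=\pi^*+2\ep$ with $\ep>0$. By Lemma \ref{LR}(i), this proves the first assertion.

Now let $\BF=\BR$. We use the following result \cite[Corollary 3.1]{Mono}: {\em in model {\rm(II)}, if the acceptance region of a nontrivial invariant test is preserved by decreasing the sample roots, then its power is strictly increasing for the coordinatewise order on the population roots.} It applies to $\varphi^*$. It carries over to (I) by conditioning on $x$, as in \cite{AD}. Indeed, given a standard Gaussian $x$, model (I) in canonical form is model (II), and the roots are the eigenvalues of $x^\dag Dx$, with $D=\operatorname{diag}(\ga_i/(1-\ga_i))$. These are nondecreasing in each $\ga_i$, and their sum is strictly increasing.

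Take $\eta>0$ small. By passing to canonical form, we see that a parameter with $\ga\leq\ga_1\leq\ga+\eta$ and $\ga_2\leq\eta$ is within total variation distance $\ep$ of a point of $\Omega_\ga$. At such parameters $E\psi\geq\pi^*+\ep$ and $E\varphi^*\geq\pi^*$. At every other parameter with $\ga_1\geq\ga$, the roots dominate $(\ga+\eta,0,\ldots)$ or $(\ga,\eta,0,\ldots)$. There $E\varphi^*\geq\pi^*+\ep'$, for a fixed $\ep'>0$. For small $s>0$, the test $(1-s)\varphi^*+s\psi$ has the required property.
\end{proof}

\subsection{An integral over $Gr(2,\BF^q)$}

We restrict $L$ to matrices of rank at most two. The appendix describes the sphere $\BS$ of traceless Hermitian $2\times2$ matrices with eigenvalues $\pm1$, the map $u\mapsto\om(u)=2uu^\dag-I$ onto it, and the Bessel functions $\IR_k$.

Let $O$ be a uniformly distributed $q\times2$ matrix with orthonormal columns. Let $B\sim\Bet(\beta+\frac12,\beta p-\beta-\frac12)$. Take $O$ and $B$ independent of each other and of $(\theta,g,G)$. A Beta variable with second parameter $0$ means the constant $1$. Set
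\begin{equation}\label{W}
B':=\frac{\|O^\dag Z\|^2}{\|Z\|^2},\qquad
\om:=\om\Bigl(\frac{O^\dag Z}{\|O^\dag Z\|}\Bigr),\qquad
W:=2\sqrt B\,\|O^\dag Z\|=2\sqrt{\ga GG'BB'} .
\end{equation}
Then $B'\sim\Bet(2\beta,\beta(q-2))$ is independent of $(\theta,g,G,B)$.

For real $a,b$ and $\om'\in\BS$, choose $r$ with
\begin{equation}\label{rank2}
rr^\dag=O\bigl((a^2+b^2)I+2ab\,\om'\bigr)O^\dag .
\end{equation}
This is possible because $p\geq2$. The singular values of $r$ are $|a+b|$, $|a-b|$ and zeros. Also $\|r^\dag Z\|^2=\|O^\dag Z\|^2(a^2+b^2+2ab\,\om\cdot\om')$. Comparing coefficients gives ${}_0F_1(\beta p;s)=E\,{}_0F_1(\beta+\frac12;Bs)$. So, by (\ref{sphere}), for $|a\pm b|<2\sg_*$,
\begin{equation}\label{Lsphere}
L(r)=E\left[\int_\BS e^{W(a\om+b\om')\cdot v}\,dv~\Big|~O\right].
\end{equation}

Let $P$ be a real polynomial in one variable. For a unit vector $u\in\BF^2$, the number $|(Ou)_q|^2$ is an affine function of $\om(u)$. Hence
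\begin{equation}\label{Y}
P\bigl(|(Ou)_q|^2\bigr)=\sum_{k\leq\deg P}Y_k(\om(u)),
\end{equation}
where $Y_k$ is a spherical harmonic of degree $k$. It depends on $O$ and is bounded uniformly in $O$. The mean of (\ref{Y}) over $O$ and $u$ is
$$
\bar P:=\mbox{the mean of $P$ under }\Bet(\beta,\beta(q-1)).
$$
Multiply (\ref{Lsphere}) by $\sum Y_k(\om')$, integrate over $\om'$ and $O$, and apply (\ref{FH}) twice. We obtain
\begin{equation}\label{Psi}
E\int_\BS L(r)\sum_kY_k(\om')\,d\om'=\sum_kE\bigl[\IR_k(aW)\IR_k(bW)Y_k(\om)\bigr]=:\Psi_P(a,b).
\end{equation}
In particular $F(r)=\Psi_1(a,b)$. The point of this formula is that the weights $\IR_k(aW)\IR_k(bW)$ are nonnegative when $b=\bar a$, that is, when the second singular value is imaginary.

For an event $\ER$, put $m(\sg,\ER):=E[e^{2\sg W}W^{-2\beta};\ER]$. Write $m(\sg)$ when $\ER$ is the whole space.

\begin{lemma}\label{tail}
The function $m$ is finite on $[0,\sg_*)$. As $\sg\uparrow\sg_*$, we have $\sg^{-2\beta}m(\sg)\to\infty$. Moreover, for fixed $A,\ep>0$, we have $m(\sg,\ER)/m(\sg)\to0$ if $\ER$ is one of the events
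\begin{equation}\label{bad}
\{\sg W\leq A\},\qquad\{G'\leq A\},\qquad\{B'\leq1-\ep\}.
\end{equation}
\end{lemma}

\begin{proof}
The first parameters of the Gamma and Beta variables in (\ref{W}) all exceed $\beta$, so $EW^{-2\beta}<\infty$. Together with (\ref{moment}), this shows that $m$ is finite. It also shows that $m(\sg,\{\sg W\leq A\})$ is bounded.

In (I), $2\sg_*W=2\sqrt{GG'BB'}$. This is at most $2\sqrt{AG}$ on the second event, and at most $\sqrt{1-\ep}\,(G+G')$ on the third. So $m(\sg,\ER)$ is bounded in all three cases. It remains to see that $m(\sg_*)=\infty$. Restrict the expectation to the region
$$
s:=\sqrt G\geq2,\qquad|\sqrt{G'}-s|\leq1,\qquad B,B'\geq1-s^{-2}.
$$
There $2\sqrt{GG'BB'}-G-G'$ is bounded below. The contribution of the region is at least a positive constant times
$$
\int_2^\infty s^{4\beta n-2}\,s^{-4\beta}\,s^{-(2\beta p-2\beta-1)}\,s^{-2\beta(q-2)}\,ds
=\int_2^\infty s^{2\beta(2n-p-q+1)-1}\,ds=\infty .
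$$

In (II), $2\sg W=4\sg\sqrt{\ga G'BB'}$, and the essential supremum of $BB'$ is $1$. Since $\log Ee^{s\sqrt{G'}}\sim s^2/4$, we get $\log m(\sg)\sim4\ga\sg^2$. On the second event $\log m(\sg,\ER)\leq O(\sg)$. On the third, $\log m(\sg,\ER)\leq(1-\ep+o(1))\,4\ga\sg^2$.
\end{proof}

Let $a=\sg+i\tau$ with $0<\sg<\sg_*$. By (\ref{upper}),
\begin{equation}\label{up}
E\bigl[|\IR_k(aW)|^2;\ER\bigr]\leq C_k|a|^{-2\beta}m(\sg,\ER).
\end{equation}
By (\ref{asym}) and Lemma \ref{tail} for the first event in (\ref{bad}), there is a constant $C$ such that, for all $\tau$ and all $\sg$ close enough to $\sg_*$,
\begin{equation}\label{low}
E|\IR_0(aW)|^2\geq C^{-1}|a|^{-2\beta}m(\sg).
\end{equation}

\subsection{Continuation to an imaginary correlation}

\begin{lemma}\label{cont}
Suppose that $L$ is constant on $\{F=c,~\|r\|<1\}$. Then, for each $\tau\geq0$, there is a $\sg\in(0,\sg_*)$ such that $a=\sg+i\tau$ satisfies
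\begin{equation}\label{imag}
\sum_kE\bigl[|\IR_k(aW)|^2Y_k(\om)\bigr]=c\bar P
\end{equation}
for every polynomial $P$. In particular $E|\IR_0(aW)|^2=c$.
\end{lemma}

\begin{proof}
Averaging over $r\mapsto Qr$ shows that the constant value of $L$ is $c$.

By (\ref{low}) with $\tau=0$ and Lemma \ref{tail}, $F(r)\to\infty$ as $\|r\|\uparrow2\sg_*$ with $r$ of rank one. By monotonicity the same holds for all $r$. So every ray from the origin crosses $\{F=c\}$ exactly once, and transversally. This level set is therefore a connected real analytic hypersurface. Since $L=c$ on a nonempty open part of it, $L=c$ on all of it. By (\ref{Psi}), for real $a,b$ with $|a\pm b|<2\sg_*$,
\begin{equation}\label{real}
\Psi_1(a,b)=c\quad\Longrightarrow\quad\Psi_P(a,b)=c\bar P.
\end{equation}

Now put $a=\sg+\sqrt s$ and $b=\sg-\sqrt s$. The product $\IR_k(aW)\IR_k(bW)$ is an entire function of $(\sg,s)$. Its modulus is at most $\exp(2W\max(|\re\sg|,|\re\sqrt s|))$. By (\ref{moment}), $\Psi_P$ is thus a real analytic function of $(\sg,s)$ on the region $|\sg|<\sg_*$, $-\infty<s<\sg_*^2$.

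For $s=-\tau^2\leq0$, we have $\Psi_1=E|\IR_0((\sg+i\tau)W)|^2$. At $\sg=0$ this is at most $1$, hence less than $c$. As $\sg\uparrow\sg_*$ it tends to infinity, by (\ref{low}). For $\sg>0$ its derivative in $\sg$ is positive, by (\ref{incr}). So the equation $\Psi_1=c$ has a unique solution $\sg(s)\in(0,\sg_*)$. By the implicit function theorem, $\sg(s)$ is analytic on an interval $(-\infty,s_0)$ with $s_0>0$.

Along this curve, $\Psi_P-c\bar P$ is analytic in $s$. By (\ref{real}) it vanishes for small $s\geq0$. Hence it vanishes for all $s\leq0$, which is (\ref{imag}).
\end{proof}

\subsection{The direction of $Z$ at infinity}

As $\tau\to\infty$, identity (\ref{imag}) will force the last coordinate of $Z/\|Z\|$ to behave, for large $Z$, like that of a uniform unit vector. The triangular form of $g$ prevents this. Set
$$
H:=|Z_q|^2/\|Z\|^2,
$$
which is a function of $(\theta,g)$.

\begin{lemma}\label{dir}
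As $s\to\infty$, the conditional law of $H$ given $G'=s$ converges weakly to
\begin{equation}\label{limit}
(1-\ell)\,\delta_0+\ell\,\Bet\bigl(\beta(n-q+1),\beta(q-1)\bigr),
\end{equation}
where $\ell=\lambda(\theta_1=\ldots=\theta_{q-1}=0)$.
\end{lemma}

\begin{proof}
Since $G'$ is independent of $\theta$, it suffices to treat a fixed $\theta$.

If $\theta_1=\ldots=\theta_{q-1}=0$, then $G'=\sum_j|g_{qj}|^2$ and $H=g_{qq}^2/G'$. So $H$ is independent of $G'$ and has the Beta law in (\ref{limit}).

Suppose now that $\theta_j\neq0$ for some $j<q$. Since $\theta^\dag y=(\theta^\dag g)U$, the number $\ga G'H$ is the squared distance from the row vector $\theta^\dag y$ to the span of the rows $y_1,\ldots,y_{q-1}$ of $y$. Decompose
$$
y=\ga^{-1}\theta\,(\theta^\dag y)+y^\perp .
$$
The Gaussian matrix $y^\perp$ is independent of $\theta^\dag y$, hence of $G'$. The $j$th row of this identity reads $\theta^\dag y=\ga\,\theta_j^{-1}(y_j-y_j^\perp)$. Therefore
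$$
H\leq\frac{\ga\,\|y_j^\perp\|^2}{|\theta_j|^2\,G'} .
$$
Given $G'=s$, the right hand side tends to $0$ in probability as $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{never}]
Suppose that $L$ is constant on $\{F=c,~\|r\|<1\}$. Take $a=\sg+i\tau$ from Lemma \ref{cont}, and let $\tau\to\infty$. Let $\mu_\tau$ be the probability measure obtained by weighting the joint law of all our variables by $c^{-1}|\IR_0(aW)|^2$.

By (\ref{up}), $c\leq C_0|a|^{-2\beta}m(\sg)$. So $m(\sg)\to\infty$, and $\sg\to\sg_*$. By (\ref{low}), $|a|^{-2\beta}m(\sg)$ then stays bounded. Now (\ref{up}) and Lemma \ref{tail} give, for every $k$ and each event $\ER$ in (\ref{bad}),
\begin{equation}\label{small}
E\bigl[|\IR_k(aW)|^2;\ER\bigr]\longrightarrow0 .
\end{equation}
We use the three events in turn.

Outside $\{\sg W\leq A\}$, the ratio $|\IR_k(aW)/\IR_0(aW)|$ is uniformly close to $1$ when $A$ is large, by (\ref{asym}). So in (\ref{imag}) we may replace each $\IR_k$ by $\IR_0$, with an error tending to zero. By (\ref{Y}), this gives
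$$
\int P\bigl(|\tilde Z_q|^2\bigr)\,d\mu_\tau\longrightarrow\bar P,\qquad
\tilde Z:=\frac{OO^\dag Z}{\|O^\dag Z\|}.
$$

Next, the squared distance from $\tilde Z$ to $Z/\|Z\|$ is $2-2\sqrt{B'}$. By (\ref{small}), $B'\to1$ in $\mu_\tau$-probability. Hence $\int P(H)\,d\mu_\tau\to\bar P$ for every polynomial $P$. So the law of $H$ under $\mu_\tau$ tends to $\Bet(\beta,\beta(q-1))$.

Finally, the weight defining $\mu_\tau$ is a function of $(G',G,B,B')$, and $(G,B,B')$ is independent of $(G',H)$. So the weighting does not change the conditional law of $H$ given $G'$. By (\ref{small}), $G'\to\infty$ in $\mu_\tau$-probability. By Lemma \ref{dir}, the law of $H$ under $\mu_\tau$ tends to (\ref{limit}).

The two limits must agree. The first has no atom, so $\ell=1$. Then $n-q+1=1$, which contradicts $n\geq p+q$.
\end{proof}

\section{Appendix: Spherical harmonics and Bessel functions}

\subsection{The sphere $\BS$}

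The traceless Hermitian $2\times2$ matrices over $\BF$ form a Euclidean space of dimension $2\beta+1$, with $\om\cdot\om'=\frac12\re\Tr\om\om'$. Let $\BS$ be its unit sphere, with the uniform probability measure. The Hopf map $u\mapsto\om(u)=2uu^\dag-I$ sends the unit sphere of $\BF^2$ onto $\BS$, and it carries uniform measure to uniform measure. It satisfies $u^\dag\om'u=\om(u)\cdot\om'$ for $\om'\in\BS$.

\subsection{The functions $\IR_k$}

The following facts are classical \cite{AAR,Wat}. Put $\nu=\beta-\frac12$, and define the entire functions
$$
\IR_k(w):=\Gamma(\nu+1)\,(2/w)^\nu I_{\nu+k}(w),\qquad k=0,1,\ldots,
$$
where $I_{\nu+k}$ is the modified Bessel function. For a spherical harmonic $Y$ of degree $k$, the Funk--Hecke formula reads
\begin{equation}\label{FH}
\int_\BS e^{w\,\om\cdot v}\,Y(\om)\,d\om=\IR_k(w)\,Y(v).
\end{equation}
In particular $|\IR_k(w)|\leq e^{|\re w|}$. Hankel's expansion gives
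\begin{equation}\label{upper}
|\IR_k(w)|^2\leq C_k\,e^{2\re w}|w|^{-2\beta}\qquad\mbox{for }\re w\geq0,
\end{equation}
and, uniformly in the imaginary part of $w$,
\begin{equation}\label{asym}
\IR_k(w)\sim\frac{2^\nu\Gamma(\nu+1)}{\sqrt{2\pi}}\,e^ww^{-\beta}\qquad\mbox{as }\re w\to\infty .
\end{equation}
The right hand side does not depend on $k$.

Finally, $\IR_0(w)=\prod_l(1+w^2/j_l^2)$, where the $j_l$ are the positive zeros of the Bessel function $J_\nu$. Therefore
\begin{equation}\label{incr}
|\IR_0(\sg+i\tau)|^2=\prod_l\frac{\bigl(\sg^2+(\tau-j_l)^2\bigr)\bigl(\sg^2+(\tau+j_l)^2\bigr)}{j_l^4},
\end{equation}
which has a positive derivative in $\sg$ for $\sg>0$.

\begin{thebibliography}{99}

\bibitem{AvM} M. Adler and P. van Moerbeke: {\em Integrals over Grassmannians and random permutations}, Adv. Math. {\bf 181} (2004), 190--249.

\bibitem{And} T. W. Anderson: {\em An Introduction to Multivariate Statistical Analysis}, 3rd ed., Wiley, 2003.

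\bibitem{AD} T. W. Anderson and S. Das Gupta: {\em Monotonicity of the power functions of some tests of independence between two sets of variates}, Ann. Math. Statist. {\bf 35} (1964), 206--208.

\bibitem{AAR} G. E. Andrews, R. Askey and R. Roy: {\em Special Functions}, Cambridge University Press, 1999.

\bibitem{BM} J. V. Bondar and P. Milnes: {\em Amenability: a survey for statistical applications of Hunt--Stein and related conditions on groups}, Z. Wahrsch. Verw. Gebiete {\bf 57} (1981), 103--128.

\bibitem{CPY} P. Carmona, F. Petit and M. Yor: {\em Beta-gamma random variables and intertwining relations between certain Markov processes}, Rev. Mat. Iberoamericana {\bf 14} (1998), 311--367.

\bibitem{GK1} N. Giri and J. Kiefer: {\em Local and asymptotic minimax properties of multivariate tests}, Ann. Math. Statist. {\bf 35} (1964), 21--35.

\bibitem{GK2} N. Giri and J. Kiefer: {\em Minimax character of the $R^2$-test in the simplest case}, Ann. Math. Statist. {\bf 35} (1964), 1475--1490.

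\bibitem{GKS} N. Giri, J. Kiefer and C. Stein: {\em Minimax character of Hotelling's $T^2$ test in the simplest case}, Ann. Math. Statist. {\bf 34} (1963), 1524--1535.

\bibitem{Kha} N. M. Khalfina: {\em On the minimax character of a complex analogue of the $T^2$-test}, Mat. Zametki {\bf 2} (1967).

\bibitem{LR} E. L. Lehmann and J. P. Romano: {\em Testing Statistical Hypotheses}, 3rd ed., Springer, 2005.

\bibitem{LPS} Yu. V. Linnik, V. A. Pliss and O. V. \v{S}alaevski\u{\i}: {\em On the theory of Hotelling's test}, Dokl. Akad. Nauk SSSR {\bf 168} (1966), 743--746.

\bibitem{Sal} O. V. \v{S}alaevski\u{\i}: {\em Minimax character of Hotelling's $T^2$ test. I}, in: Investigations in Classical Problems of Probability Theory and Mathematical Statistics, Consultants Bureau, 1971. Announced in Dokl. Akad. Nauk SSSR {\bf 180} (1968).

\bibitem{Sch} R. Schwartz: {\em Locally minimax tests}, Ann. Math. Statist. {\bf 38} (1967), 340--359.

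\bibitem{Wat} G. N. Watson: {\em A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{Mono} {\em Stochastic monotonicity of noncentral Wishart eigenvalues}, preprint, arXiv:2612.44485.

\end{thebibliography}

\end{document}
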